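\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Sym}{\mathbb S}
\newcommand{\PP}{\mathbf P}
\newcommand{\data}{\textnormal{\texttt{data}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ob}{\overline\Omega}

\title{Global Schauder Bounds and Hessian Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Schauder estimates up to the boundary for the $k$-Hessian equation, for every $2\le k\le n$. On a uniformly $(k-1)$-convex domain with $C^3$ boundary and $C^3$ boundary values, a positive $C^{0,\alpha}$ right-hand side gives a solution in $C^{2,\alpha}(\Ob)$. This extends to all orders $k$ the theorem of Trudinger \& Wang on the Monge--Amp\`ere equation. As in the work of De Filippis \& Mingione on nonuniformly elliptic problems, the unknown supremum is left on the right-hand side of the estimates, where it multiplies a potential of the data, and is then reabsorbed.
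\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about second derivative bounds for solutions to the Dirichlet problem
\begin{equation}\label{dir}
\sigma_k(D^2u)=f\quad\text{in }\Omega,\qquad u=\varphi\quad\text{on }\partial\Omega,
\end{equation}
when $f$ is positive and cannot be differentiated. Here $\Omega\subset\R^n$ is a bounded domain, $2\le k\le n$, and $\sigma_j(A)$ is the $j$-th elementary symmetric function of the eigenvalues of a symmetric matrix $A$. The equation is elliptic on the cone
\[
\Gamma_k:=\{A\,:\ \sigma_1(A)>0,\dots,\sigma_k(A)>0\},
\]
but its ellipticity ratio can blow up with $|D^2u|$. We use the customary notions.

\begin{definition}
A function $u\in C^2(\Ob)$ is admissible if $D^2u\in\Gamma_k$ in $\Ob$. The domain $\Omega$ is uniformly $(k-1)$-convex if the second fundamental form of $\partial\Omega$, taken with respect to the inner normal, belongs to $\Gamma_{k-1}$ at every boundary point.
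\end{definition}

For smooth data, problem \eqref{dir} was solved in such domains by Caffarelli, Nirenberg \& Spruck \cite{CNS}; see also Trudinger \cite{Tr} and the survey \cite{Wsur}. These proofs differentiate the equation twice. Linear theory suggests that no derivative of $f$ should be needed, and leads to the following

\medskip
\noindent{\bf Problem.} {\em Decide whether the admissible solution to \eqref{dir} belongs to $C^{2,\alpha}(\Ob)$ when $f$ is only known to be positive and $\alpha$-H\"older continuous.}
\medskip

For $k=1$ this is classical Schauder theory. For $k=n$ the interior theory is due to Caffarelli \cite{Ca}, and the global answer is the

\medskip
\noindent{\bf Trudinger--Wang Theorem} \cite{TW}. {\em Let $\Omega$ be uniformly convex, $\partial\Omega\in C^3$, $\varphi\in C^3(\Ob)$ and $0<f\in C^{0,\alpha}(\Ob)$. Then the convex solution to $\det D^2u=f$ with boundary values $\varphi$ belongs to $C^{2,\alpha}(\Ob)$.}
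\medskip

Savin \cite{Sa} later gave a pointwise version. Both proofs rely on convexity and affine invariance, which are lost when $k<n$.

There has been much recent progress with H\"older data. For the complex Monge--Amp\`ere equation, $C^{2,\alpha}$ estimates were proved by Li, Wang \& Zheng \cite{LWZ} on compact K\"ahler manifolds, and by Huang \& Zhang \cite{HZ} for the Dirichlet problem in strongly pseudoconvex domains. Deng, Hu, Huang, Liu, Sheng \& Zhang \cite{DHH} proved them in the interior for solutions of class $C^{1,\beta}$, $\beta>1-2/n$. Complex $k$-Hessian equations on compact Hermitian manifolds are treated in \cite{Herm}. For the real $k$-Hessian equation, interior results are due to Jin, Liu \& Zhang \cite{JLZ} and to Lyu \cite{Ly}; see \cite{JLZ} also for references on the case $k=2$. When $k\ge3$, a purely interior theory has to assume something on the solution, because of the singular examples of Urbas \cite{Ur}. To our knowledge, the Problem above has remained open for $1<k<n$.

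\subsection{Schauder estimates up to the boundary}
We answer it under the assumptions of Trudinger \& Wang.

\begin{theorem}\label{t1}
Let $2\le k\le n$ and $\alpha\in(0,1)$. Let $\Omega\subset\R^n$ be a bounded, uniformly $(k-1)$-convex domain with $\partial\Omega\in C^3$, let $\varphi\in C^3(\Ob)$, and let $f\in C^{0,\alpha}(\Ob)$ with $\inf f>0$. Then \eqref{dir} has a unique admissible solution $u\in C^{2,\alpha}(\Ob)$, and
\[
\|u\|_{C^{2,\alpha}(\Ob)}\le c\big(n,k,\alpha,\Omega,\varphi,\inf f,\|f\|_{C^{0,\alpha}(\Ob)}\big).
\]
\end{theorem}

The exponent $\alpha$ is clearly the best possible. For $k=n$ we obtain a new proof of the Trudinger--Wang Theorem, which uses neither sections nor Caffarelli's interior theory for the Monge--Amp\`ere equation. In that case $C^3$ cannot be replaced by $C^{2,1}$, by examples of Wang \cite{W96}; we do not claim this for $k<n$. Theorem \ref{t1} follows from Theorem \ref{t2} in Section \ref{sec4}, a global bound on $D^2u$ that holds under a Dini-type condition on $f$.

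\subsection{Potentials and reabsorption}
We reabsorb the unknown supremum, as in the work of De Filippis \& Mingione \cite{DM} on Lipschitz bounds for nonuniformly elliptic integrals. There, the dependence on $x$ is not removed by freezing coefficients, but is treated as a datum. The supremum to be estimated, which controls the ellipticity ratio, is allowed to appear in the constants with an explicit power. An iteration over scales sums the errors into a potential of the datum. The supremum is then reabsorbed, either because its power is below one or because the potential is small on small balls \cite[Sections 6 and 8]{DM}.

Our argument resembles this scheme, one derivative higher, with maximum principles in place of Caccioppoli inequalities. If $\omega$ is a modulus of continuity of $\log f$, the relevant potential is
\begin{equation}\label{pot}
\PP(r):=\int_0^r\sqrt{\omega(\tau)}\,\frac{d\tau}{\tau}.
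\end{equation}
With $\Lambda\approx\|D^2u\|_{L^\infty}$, and $d$ denoting the distance to the boundary, we prove in turn that
\begin{equation}\label{three}
|D^2_{\rm tan}u|\lesssim 1+\Lambda d,\qquad
|D_{\rm tan}(u-\varphi)|\lesssim \PP(\Lambda^{-1/2})\sqrt\Lambda\,d,\qquad
\Lambda\lesssim 1+\sqrt{\PP(\Lambda^{-1/2})}\,\Lambda .
\end{equation}
The second estimate is the central one. The equation bounds the double normal derivative by the square of the mixed ones, so $\sqrt\Lambda$ is exactly the critical power. It is reached because, in the thin layer where the first estimate is effective, a barrier needs only the lowest eigenvalue of the linearized operator, which is at least of order $1/\Lambda$.

\subsection{Remarks and organization of the paper}
Several ingredients are borrowed. Differentiation along rigid motions that osculate the boundary comes from \cite{CNS}. So does the shape of the barrier in Lemma \ref{barrier}, which we rescale to cover $C^3$ data, as in \cite{W96} for $k=n$. Bounding tangential second derivatives in terms of the full Hessian recalls Krylov's approach to degenerate equations, as presented in \cite{ITW}. Averages of a solution are used as subsolutions by Caffarelli \& Silvestre \cite{CS}. Lemma \ref{stab} is a form of the self-concordance of $-\log\sigma_k$, for which see G\"uler \cite{Gu}. We use no result from the recent works quoted above. Since they already treat H\"older data away from the boundary, we claim no priority for the interior part of the argument.

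Sections \ref{sec2} and \ref{sec3} contain notation and preliminaries. In Section \ref{sec4} we fix the assumptions and state Theorem \ref{t2}. The a priori estimates are in Section \ref{sec5}, and the two theorems are proved in Section \ref{sec6}.

\section{Basic notation}\label{sec2}

The letter $c$ stands for a constant larger than one, which may change at each occurrence. We write $\Sym^m$ for the symmetric $m\times m$ matrices, with $A\cdot M=\tr(AM)$ and $|A|^2=A\cdot A$. For $A\in\Sym^n$, we let $A'\in\Sym^{n-1}$ be its upper left block and $p_A:=(A_{1n},\dots,A_{n-1,n})$. When needed, vectors of $\R^{n-1}$ and matrices of $\Sym^{n-1}$ are completed by zeros. We abbreviate
\[
\Gamma:=\Gamma_k\subset\Sym^n,\qquad \Gamma':=\Gamma_{k-1}\subset\Sym^{n-1},\qquad a(A):=D(\log\sigma_k)(A)\in\Sym^n .
\]
We put $d(x):=\operatorname{dist}(x,\partial\Omega)$, and we extend $\varphi$ to a function in $C^3(\R^n)$.

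A \emph{boundary chart} is a system of Euclidean coordinates $x=(x',x_n)$ whose origin lies on $\partial\Omega$, with inner normal $e_n$. Near the origin we then have $\Omega=\{x_n>\gamma(x')\}$, with $\gamma\in C^3$, $\gamma(0)=0$ and $D\gamma(0)=0$. We set
\[
\kappa:=D^2\gamma(0),\qquad s:=x',\qquad t:=x_n-\gamma(x').
\]
The equation keeps its form in every boundary chart, and no constant will depend on the chart. By compactness there is $\kappa_0\in(0,1)$ such that $\kappa-\kappa_0I'\in\Gamma'$ in every chart.

\section{Cones and defining functions}\label{sec3}

The following facts are standard \cite{CNS,Ga,Wsur}. The sets $\Gamma$ and $\Gamma'$ are open convex cones containing the positive definite matrices. The function $\sigma_k$ vanishes on $\partial\Gamma$, and $\sigma_{k-1}$ vanishes on $\partial\Gamma'$. On $\Gamma$ the function $\log\sigma_k$ is concave and increasing. For $A\in\Gamma$ and $M\in\overline\Gamma$ we have $a(A)\cdot M\ge0$ and, with $c\equiv c(n)$,
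\begin{equation}\label{alg1}
a(A)\ge\frac{I}{c|A|},\qquad \tr a(A)\ge\frac{1}{c\,\sigma_k(A)^{1/k}},\qquad |A|\le\tr A,\qquad A'\in\Gamma'.
\end{equation}
The third inequality holds in all of $\overline{\Gamma_2}$. Expanding along the last row gives
\begin{equation}\label{exp}
\sigma_j(A)=A_{nn}\sigma_{j-1}(A')+\sigma_j(A')-D\sigma_{j-1}(A')p_A\cdot p_A,\qquad 1\le j\le n,
\end{equation}
where $\sigma_0:=1$ and $\sigma_n(A'):=0$. The case $j=2$ of \eqref{exp}, and the first inequality in \eqref{alg1} tested with $e_n$, yield
\begin{equation}\label{alg2}
|p_A|^2\le c|A||A'|,\qquad \sigma_k(A)\le c|A|\,\sigma_{k-1}(A')\qquad\text{for }A\in\Gamma .
\end{equation}
Identity \eqref{exp} also gives the following property.
\begin{itemize}
\item[(C)] If $A'$ ranges in a compact subset of $\Gamma'$ and $p_A$ in a bounded set, then $A\in\Gamma$ for $A_{nn}$ large, and $\sigma_k(A)\to\infty$ uniformly as $A_{nn}\to\infty$.
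\end{itemize}
Finally, we recall G\aa rding's theorem \cite{Ga}. For $A\in\Gamma$ and $M\in\Sym^n$ there are real numbers $\mu_1,\dots,\mu_k$, the $A$-eigenvalues of $M$, such that
\[
\sigma_k(\lambda A+M)=\sigma_k(A)\prod_{i=1}^k(\lambda+\mu_i)\qquad\text{for all }\lambda\in\R .
\]
They are all positive if and only if $M\in\Gamma$. Their sum is $a(A)\cdot M$.

\begin{lemma}\label{stab}
Let $A,M\in\Gamma$ and $\mathcal D:=a(A)\cdot(M-A)-\log\sigma_k(M)+\log\sigma_k(A)$. Then $\mathcal D\ge0$ and, with $c\equiv c(n)$,
\[
|M-A|\le c(\sqrt{\mathcal D}+\mathcal D)|A|,\qquad
|M'-A'|\le c(\sqrt{\mathcal D}+\mathcal D)\big(|A'|+\sigma_k(A)^{1/k}\big).
\]
\end{lemma}

\begin{proof}
In terms of the $A$-eigenvalues of $M$ we have $\mathcal D=\sum_i(\mu_i-1-\log\mu_i)$. Hence
\[
\eta:=\max_i|\mu_i-1|\le c(\sqrt{\mathcal D}+\mathcal D).
\]
Let $E:=M-A$. The $A$-eigenvalues of $\eta A\pm E$ are nonnegative, so $\eta A\pm E\in\overline\Gamma$ and $|\eta A\pm E|\le\eta\tr A\pm\tr E$. Adding the two inequalities gives $|E|\le\eta\tr A$, and the first estimate follows. If $k\ge3$, then $\eta A'\pm E'\in\overline{\Gamma'}\subset\overline{\Gamma_2}$, and the same argument gives $|E'|\le\eta\tr A'$.

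If $k=2$, consider the form $\langle X,Y\rangle:=\tr X\tr Y-X\cdot Y$. It is Lorentzian and $\langle X,X\rangle=2\sigma_2(X)$, so it is negative definite on the orthogonal complement of $A$. Write $E=\lambda A+E_0$ with $\langle A,E_0\rangle=0$, and define $\nu\ge0$ by $\langle E_0,E_0\rangle=-\nu^2\langle A,A\rangle$. The $A$-eigenvalues of $E$ are $\lambda\pm\nu$, so $|\lambda|+\nu=\eta$. For a unit vector $e$ let $Z:=I/(n-1)-e\otimes e$. Then $\langle Z,X\rangle=Xe\cdot e$ for every $X$, and $\langle Z,Z\rangle\ge-1$. The Cauchy--Schwarz inequality on the complement of $A$ gives
\[
|E_0e\cdot e|^2\le\nu^2\langle A,A\rangle\left(\frac{\langle Z,A\rangle^2}{\langle A,A\rangle}-\langle Z,Z\rangle\right)\le\nu^2\big(|Ae\cdot e|^2+2\sigma_2(A)\big).
\]
Therefore $|Ee\cdot e|\le\eta\big(|Ae\cdot e|+\sqrt{2\sigma_2(A)}\big)$. It remains to let $e$ vary in $e_n^\perp$.
\end{proof}

As in \cite{CNS}, uniform $(k-1)$-convexity provides $b\in C^3(\Ob)$ and $\theta\in(0,1)$ such that
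\begin{equation}\label{defb}
d/c\le b\le cd,\qquad b=d+O(d^2),\qquad -D^2b-3\theta I\in\Gamma\quad\text{in }\Ob .
\end{equation}
Indeed, by (C) the function $-d+Nd^2$ is admissible in a thin collar of $\partial\Omega$ when $N$ is large. One takes as $-b$ its regularized maximum with $\delta_1|x|^2-\delta_2$, for suitable $0<\delta_1\ll\delta_2\ll1$. In a boundary chart we put
\begin{equation}\label{defpsi}
\psi(x):=b(x)+\theta|x|^2,\qquad\text{so that}\qquad -D^2\psi-\theta I\in\Gamma\quad\text{in }\Ob .
\end{equation}
Note that $\psi$ is comparable to $d+|x|^2$. Moreover $D\psi(0)=e_n$, so $|D\psi|\ge1/2$ wherever $\psi$ is small enough.

\section{Assumptions and a general result}\label{sec4}

We keep the assumptions of Theorem \ref{t1} on $k$, $\Omega$ and $\varphi$. On $f\colon\Ob\to(0,\infty)$ we only require that
\begin{equation}\label{assf}
|\log f(x)-\log f(y)|\le\omega(|x-y|),\qquad \PP(1)<\infty .
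\end{equation}
Here $\PP$ is as in \eqref{pot}, and $\omega\colon[0,\infty)\to[0,\infty)$ is continuous, concave and nondecreasing, with $\omega(0)=0$. We may and do assume that $\omega(\tau)\ge\tau$ for $\tau\le1$. Concavity gives $\omega(\lambda\tau)\le\lambda\omega(\tau)$ for $\lambda\ge1$, and therefore
\begin{equation}\label{dyadic}
\sum_{j\ge0}\sqrt{\omega(2^{-j}r)}\le c\,\PP(r).
\end{equation}
The parameters on which the constants depend are collected in
\[
\data:=\big(n,k,\Omega,\varphi,\inf f,\sup f,\omega(\cdot)\big).
\]
The function $\varphi$ enters only through its $C^3$ norm and the modulus of continuity of $D^3\varphi$.

\begin{theorem}\label{t2}
Let $u\in C^2(\Ob)$ be an admissible solution to \eqref{dir}, under assumption \eqref{assf}. Then $\|u\|_{C^2(\Ob)}\le c(\data)$.
\end{theorem}

Condition \eqref{assf} covers all positive H\"older continuous functions, and also moduli such as $|\log\tau|^{-\beta}$ with $\beta>2$. We do not know whether the usual Dini condition would suffice.

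\section{A priori estimates}\label{sec5}

In this section $u$ is as in Theorem \ref{t2}, $w:=u-\varphi$, and all constants depend only on $\data$. We set
\begin{equation}\label{param}
\Lambda:=1+\max_{\Ob}|D^2u|,\qquad r:=\Lambda^{-1/2},\qquad \eps:=\PP(r),\qquad K:=\eps\sqrt\Lambda,\qquad \varrho:=\frac{1}{\sqrt\eps\,\Lambda}.
\end{equation}
Our aim is to bound $\Lambda$. We can therefore assume that $\Lambda\ge\Lambda_0(\data)$, for a threshold that will be enlarged finitely many times. In particular, $r$ and $\eps$ are as small as we please. Since $\eps\ge\sqrt r$, we have
\begin{equation}\label{rel}
1\le\Lambda\varrho\le K,\qquad Kr=\eps,\qquad K\varrho=\sqrt\eps\,r .
\end{equation}

\subsection{First bounds}
For $N$ large, $\varphi-Nb$ is an admissible subsolution and $\varphi+Nb$ is superharmonic. Since $\Delta u>0$, comparison gives $|w|\le cb$. Hence the inner normal derivative $g$ of $w$ on $\partial\Omega$ satisfies $|g|\le c$. Integrating from the nearest boundary point, we find
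\begin{equation}\label{first}
|w|\le cb,\qquad |Dw|\le c(1+\Lambda d)\qquad\text{in }\Ob .
\end{equation}
In a boundary chart, differentiating $w(s,\gamma(s))=0$ twice gives $(D^2w(0))'=-g(0)\kappa$. Thus $|(D^2u(0))'|\le c$, and \eqref{alg2} shows that the mixed derivatives $D_iD_nw(0)$, $i<n$, are bounded by $c\sqrt\Lambda$. These are the tangential derivatives of $g$ at the origin. Therefore
\begin{equation}\label{glip}
|g(y_1)-g(y_2)|\le c\sqrt\Lambda\,|y_1-y_2|\qquad\text{for }y_1,y_2\in\partial\Omega .
\end{equation}

\subsection{Iteration over scales}
Let $|e|=1$ and $h>0$, and suppose that the segment $J=[x-he,x+he]$ lies in $\Ob$. For $v\in C^2(\Ob)$ we define
\[
S_{h,e}v(x):=\frac3{h^3}\int_{-h}^h\big[v(x+\tau e)-v(x)\big]\,d\tau=\frac3{2h^3}\int_{-h}^h(h-|\tau|)^2\,v_{ee}(x+\tau e)\,d\tau .
\]
Then $S_{h,e}v(x)\to v_{ee}(x)$ as $h\to0$, and
\begin{equation}\label{Sbd}
|S_{h,e}v(x)|\le\min\Big\{\max_J|D^2v|,\ 12h^{-2}\max_J|v|\Big\}.
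\end{equation}
Differentiating the second expression in $h$ gives
\begin{equation}\label{Sder}
h\,\partial_hS_{h,e}v(x)=\frac32\int_{-1}^1(1-|\tau|)(3|\tau|-1)\big[v_{ee}(x+h\tau e)-v_{ee}(x)\big]\,d\tau .
\end{equation}
The term $v_{ee}(x)$ could be inserted because the kernel has zero mean.

\begin{proposition}\label{iter}
There exists $R_*\equiv R_*(\data)\in(0,1]$ with the following property. Let $\mathcal E$ be either the set of all unit vectors or, in a boundary chart, the set of unit vectors orthogonal to $e_n$. Let $R\le R_*$ and $m\ge1$, and let $\zeta\in C^2(\Ob)$ satisfy $\zeta\ge1$ and $-D^2\zeta\in\overline\Gamma$. Assume that
\begin{equation}\label{hyp}
S_{h,e}u(x)\le m\zeta(x)
\end{equation}
for all $e\in\mathcal E$ and all segments $J\subset\Ob$ with $0<h\le R$ such that either $h=R$ or $J\cap\partial\Omega\ne\emptyset$. Then $|D^2u|\le cm\zeta$ in $\Ob$ in the first case, and $|(D^2u)'|\le cm\zeta$ in $\Ob$ in the second.
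\end{proposition}

\begin{proof}
Let $Q\ge1$ be the least number such that $u_{ee}\le Q\zeta$ in $\Ob$ for all $e\in\mathcal E$. Both $D^2u$ and $(D^2u)'$ have positive trace. Hence
\begin{equation}\label{Qbd}
|D^2u|\le cQ\zeta\quad\text{in the first case},\qquad |(D^2u)'|\le cQ\zeta\quad\text{in the second},
\end{equation}
and it suffices to prove that $Q\le2m$. Fix a small $h_1>0$. With $c_*$ to be chosen, we maximize
\[
\mathcal Z(x,e,h):=\frac{S_{h,e}u(x)}{\zeta(x)}+c_*Q\,\PP(h)
\]
over the compact set where $e\in\mathcal E$, $h_1\le h\le R$ and $J\subset\Ob$. Let $(x,e,h)$ be a maximum point and let $q:=S_{h,e}u(x)/\zeta(x)$. We claim that $q\le m$.

Otherwise \eqref{hyp} forces $h<R$ and $J\subset\Omega$. The $C^2$ function $S_{h,e}u-q\zeta$ then has a local maximum at $x$. Put $A:=D^2u(x)$ and $M_\tau:=D^2u(x+h\tau e)$. Since $q>0$,
\[
\frac3{h^2}\int_{-1}^1a(A)\cdot(M_\tau-A)\,d\tau=a(A)\cdot D^2S_{h,e}u(x)\le q\,a(A)\cdot D^2\zeta(x)\le0 .
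\]
Let $\mathcal D_\tau$ be the quantity that Lemma \ref{stab} associates with $A$ and $M_\tau$. The last display and the equation give
\[
\int_{-1}^1\mathcal D_\tau\,d\tau\le\int_{-1}^1\big[\log f(x)-\log f(x+h\tau e)\big]\,d\tau\le2\omega(h).
\]
As $\omega(h)\le\omega(1)$, it follows that $\int_{-1}^1(\sqrt{\mathcal D_\tau}+\mathcal D_\tau)\,d\tau\le c\sqrt{\omega(h)}$. We now use \eqref{Sder}, Lemma \ref{stab} and \eqref{Qbd}, together with $\sigma_k(A)^{1/k}\le c\le cQ\zeta(x)$. In both cases we obtain
\[
|h\,\partial_hS_{h,e}u(x)|\le\tilde c\sqrt{\omega(h)}\,Q\zeta(x),\qquad\tilde c\equiv\tilde c(\data).
\]
With $c_*:=\tilde c+1$ this gives $\partial_h\mathcal Z(x,e,h)>0$. Since $h$ can be slightly increased, we have a contradiction, and the claim follows.

Thus $\mathcal Z\le m+c_*Q\,\PP(R)$ on the whole set, for every small $h_1$. Letting $h=h_1\to0$, we find
\[
Q\le m+c_*\PP(R_*)\,Q .
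\]
We choose $R_*$ so that $c_*\PP(R_*)\le1/2$, and reabsorb.
\end{proof}

\subsection{Tangential second derivatives}

\begin{proposition}\label{tang}
In every boundary chart, $|(D^2u)'|\le c(1+\Lambda\psi)$ holds in $\Ob$.
\end{proposition}

\begin{proof}
We apply Proposition \ref{iter} with $e\perp e_n$, $\zeta:=1+\Lambda\psi$ and $R:=r$. We have to check \eqref{hyp} with $m=c$. Since $\partial_eb(0)=0$, we have $|\partial_eb(y)|\le c|y|$ in $\Ob$. Hence
\begin{equation}\label{bosc}
\operatorname*{osc}_Jb\le ch(|x|+h).
\end{equation}
If $h=r$, then \eqref{first} and \eqref{bosc} give $|w|\le c(\psi(x)+r^2)$ on $J$. By \eqref{Sbd} we obtain $S_{h,e}u(x)\le c(1+\Lambda\psi(x))$.

Now let $h\le r$, and let $J$ contain a point $y_0\in\partial\Omega$. By \eqref{bosc}, every $y\in J$ satisfies $d(y)\le ch(|x|+h)$. A boundary point $\bar y$ nearest to $y$ satisfies $|\bar y-y_0|\le4h$, and Taylor's formula gives $|w(y)-g(\bar y)d(y)|\le c\Lambda d(y)^2$. Using \eqref{defb}, \eqref{glip} and $\Lambda h^2\le1$, we get
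\[
|w(y)-g(y_0)b(y)|\le c\sqrt\Lambda\,h\,d(y)+c\Lambda d(y)^2\le ch^2(1+\Lambda|x|^2).
\]
The function $\varphi+g(y_0)b$ has bounded second derivatives. Therefore \eqref{Sbd} again gives $S_{h,e}u(x)\le c(1+\Lambda\psi(x))$.
\end{proof}

\subsection{Mixed derivatives}
In a boundary chart, given a unit vector $e\perp e_n$, we consider the vector field
\[
\xi_e(x):=e+(\kappa e\cdot x)\,e_n-x_n\,\kappa e .
\]
Its linear part is skew-symmetric, so its flow $\Phi_\tau$ consists of rigid motions.

\begin{proposition}\label{mixed}
With $K$ as in \eqref{param}, $|\xi_e\cdot Dw|\le cK\psi$ holds in $\Ob$.
\end{proposition}

\begin{proof}
Write $\xi:=\xi_e$. For $0<h\le r$ we put
\[
U_h:=\{x\,:\ \Phi_\tau x\in\Omega\ \text{ for }0\le\tau\le h\},\qquad W_h:=w\circ\Phi_h-w\quad\text{on }\overline{U_h}.
\]

\emph{Step 1: Three properties of $W_h$.} On $\partial\Omega$, near the origin,
\[
\xi\cdot(-D\gamma,1)=\kappa e\cdot x'-\partial_e\gamma+\gamma\,\kappa e\cdot D\gamma=O(|x'|^2).
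\]
Thus $|\xi\cdot Db|\le c|x|^2$ on $\partial\Omega$. Since $\xi\cdot Db$ is Lipschitz, it follows that $|\xi\cdot Db|\le c\psi$ in $\Ob$, and so $|\xi\cdot D\psi|\le c\sqrt\psi$. Consequently, for $0\le\tau\le2h$ and as long as the orbit stays in $\Ob$,
\begin{equation}\label{orbit}
\psi(\Phi_\tau x)\le c(\psi(x)+h^2),\qquad|b(\Phi_\tau x)-b(x)|\le ch(\psi(x)+h^2).
\end{equation}
If $x\in\overline{U_h}\setminus U_{2h}$, the orbit stays in $\Ob$ up to time $h$ and reaches $\partial\Omega$ by time $2h$. Then \eqref{orbit} bounds both $b(x)$ and $b(\Phi_hx)$ by $ch(\psi(x)+h^2)$. By \eqref{first},
\begin{equation}\label{Wbd}
|W_h|\le ch(\psi+h^2)\qquad\text{on }\overline{U_h}\setminus U_{2h},\ \text{ and in particular on }\partial U_h .
\end{equation}

Next, $|\xi|\le c$ and $|\xi\cdot e_n|\le c|x|$. With $A=D^2u(x)$, Proposition \ref{tang} and \eqref{alg2} give
\[
|A\xi\cdot\xi|\le c\big(|A'|+|x||p_A|+\Lambda|x|^2\big)\le c(1+\Lambda\psi).
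\]
By \eqref{first}, the same bound holds for $D^2w\,\xi\cdot\xi+Dw\cdot(D\xi)\xi$, which is the second derivative of $w$ along the flow. Using \eqref{orbit} and $\Lambda h^2\le1$, we conclude that
\begin{equation}\label{Wsec}
|W_{2h}-2W_h|\le ch^2(1+\Lambda\psi)\qquad\text{in }U_{2h}.
\end{equation}

Finally, let $Lv:=a(D^2u)\cdot D^2v$ and $T:=\tr a(D^2u)$. By \eqref{alg1} and \eqref{defpsi},
\begin{equation}\label{Lpsi}
T\ge1/c,\qquad a(D^2u)\ge I/(c\Lambda),\qquad L\psi\le-\theta T .
\end{equation}
Since $\Phi_h$ is rigid, $u\circ\Phi_h$ is admissible and solves the equation with datum $f\circ\Phi_h$. Concavity gives
\[
L(u\circ\Phi_h-u)\ge\log f\circ\Phi_h-\log f\ge-c\,\omega(h).
\]
Moreover $|D^2(\varphi\circ\Phi_h-\varphi)|\le ch$, because $\varphi\in C^3$. Therefore
\begin{equation}\label{LW}
LW_h\ge-c\,\omega(h)-chT\qquad\text{in }U_h .
\end{equation}

\emph{Step 2: The first scale.} Let $h_0:=r\sqrt{\omega(r)}\le r$ and $h_j:=2^{-j}h_0$. With constants $c_0,c_1$ to be chosen, we define
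\[
H_0:=c_0\,\frac{\omega(h_0)}{h_0},\qquad H_j:=H_{j-1}+c_1\Big(h_j\Lambda+\sqrt{\omega(h_j)\Lambda}\Big).
\]
Both $\omega(h_0)/h_0$ and $h_0\Lambda$ are at most $\sqrt{\omega(r)\Lambda}$. Hence \eqref{dyadic} gives
\begin{equation}\label{Hbd}
c_0\le H_j\le c\,(c_0+c_1)\,\eps\sqrt\Lambda\qquad\text{for all }j\ge0 .
\end{equation}
Once $c_0$ and $c_1$ have been fixed in terms of $\data$, we enlarge $\Lambda_0$ so that $H_j\le\sqrt\Lambda$ for all $j$. We shall prove by induction that
\begin{equation}\label{ind}
W_{h_j}\le H_jh_j(\psi+h_j^2)\qquad\text{in }U_{h_j}.
\end{equation}
For $j=0$ this follows from the maximum principle if $c_0$ is large, by \eqref{Wbd}, \eqref{Lpsi}, \eqref{LW} and $h_0\le\omega(h_0)$. We also take $c_0$ larger than the constant in \eqref{Wbd}, and such that $\theta c_0$ is larger than the constant in \eqref{LW}.

\emph{Step 3: From one scale to the next.} Assume \eqref{ind} for $j-1$, and write $h:=h_j$ and $H:=H_{j-1}$. Note that $Hh\le1$. Using \eqref{Wsec} in $U_{2h}$, and \eqref{Wbd} elsewhere, we get
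\[
W_h\le(H+ch\Lambda)\,h\psi+ch^2\qquad\text{on }\overline{U_h}.
\]
We have to remove the last term. To this end, set
\[
\ell:=\frac h{\sqrt{\omega(h)\Lambda}},\qquad\tilde H:=H+ch\Lambda+\frac{ch}\ell=H+c\Big(h\Lambda+\sqrt{\omega(h)\Lambda}\Big),
\]
so that $W_h\le\tilde Hh\psi$ on $\overline{U_h}\cap\{\psi\ge\ell\}$. Since $\ell\le\sqrt{h/\Lambda}$ is small, we have $|D\psi|\ge1/2$ in $V:=U_h\cap\{\psi<\ell\}$. There we consider
\[
\chi:=\tilde Hh(\psi+h^2)+N\omega(h)\Lambda\,\psi(2\ell-\psi).
\]
By \eqref{Lpsi} and \eqref{LW}, for a large constant $N\equiv N(\data)$,
\begin{align*}
L\chi&=\big[\tilde Hh+2N\omega(h)\Lambda(\ell-\psi)\big]L\psi-2N\omega(h)\Lambda\,a(D^2u)D\psi\cdot D\psi\\
&\le-\theta c_0hT-N\omega(h)/c<LW_h\qquad\text{in }V .
\end{align*}
On $\partial V$ we have $W_h\le\chi$, by \eqref{Wbd} and by the choice of $\tilde H$. The maximum principle gives
\[
W_h\le\chi\le\Big(\tilde H+2N\sqrt{\omega(h)\Lambda}\Big)h(\psi+h^2)\qquad\text{in }V .
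\]
This proves \eqref{ind} for $j$, with a constant $c_1$ that depends only on $\data$.

Every $x\in\Omega$ lies in $U_{h_j}$ for large $j$. We divide \eqref{ind} by $h_j$, let $j\to\infty$ and use \eqref{Hbd}, obtaining $\xi_e\cdot Dw\le cK\psi$. The proof is complete, since $\xi_{-e}=-\xi_e$.
\end{proof}

\subsection{An upper barrier}
In a boundary chart we define the critical slope
\[
\lambda_*:=\sup\big\{\lambda\in\R\,:\ (D^2\varphi(0))'-\lambda\kappa\in\Gamma'\big\},\qquad B_*:=(D^2\varphi(0))'-\lambda_*\kappa .
\]
Since $\kappa-\kappa_0I'\in\Gamma'$, we have $|\lambda_*|\le c$ and $B_*\in\partial\Gamma'$. The next lemma uses neither $\Lambda$ nor the continuity of $f$.

\begin{lemma}\label{barrier}
There exist $\delta_0,t_*>0$, depending on $\data$, such that $w(te_n)\le(\lambda_*-\delta_0)t$ for $0\le t\le t_*$.
\end{lemma}

\begin{proof}
Let $Y\in\Sym^{n-1}$ support $\Gamma'$ at $B_*$, so that $Y\cdot B_*=0$ and $Y\cdot B>0$ for $B\in\Gamma'$. Then $Y\ge0$. We normalize $\tr Y=1$, which gives $Y\cdot\kappa\ge\kappa_0$. If $B\in\Gamma'$, the segment joining $B$ to $B-(Y\cdot B)I'$ meets $\partial\Gamma'$, where $\sigma_{k-1}=0$. Therefore
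\begin{equation}\label{YB}
\sigma_{k-1}(B)\le c\,Y\cdot B\qquad\text{for $B$ in a bounded subset of }\Gamma' .
\end{equation}

Set $\varsigma:=\kappa_0/8$ and $z:=t+\varsigma|s|^2$. Near the origin, choose rotations $O(x)$ that depend smoothly on $Dz(x)$, with $O(0)=I$ and $Oe_n=Dz/|Dz|$. For $l\in\R^{n-1}$ let
\[
V_0:=\varphi+(\lambda_*+l\cdot s)\,t,\qquad\mathfrak m(x):=Y\cdot(O^TD^2V_0\,O)' .
\]
The function $\mathfrak m$ is of class $C^1$, and $\mathfrak m(0)=Y\cdot B_*=0$. Note that $(O^TDt)'=-2\varsigma s+O(|s|^2)$. Hence the contribution of $(l\cdot s)t$ to $\mathfrak m$ is
\[
-\big[(Y\cdot\kappa)\,l+4\varsigma Yl\big]\cdot s+O(|s|^2).
\]
Since $(Y\cdot\kappa)I'+4\varsigma Y\ge\kappa_0I'$, we can choose $l$, with $|l|\le c$, so that $D_{x'}\mathfrak m(0)=0$.

With $R,\delta\in(0,1)$ small and $M$ large, consider the set $\mathcal C:=\{|s|<R,\ 0<t<R^2\}\subset\Omega$ and the function
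\[
V:=V_0+MR^{-2}z^2-\delta R^2\,(t-|s|^2).
\]
Where $t=0$ we have $V\ge\varphi=u$. On the rest of $\partial\mathcal C$ we have $z\ge\varsigma R^2$, and so $V-\varphi\ge(M\varsigma-c)t$. By \eqref{first} we can fix $M\equiv M(\data)$ such that $V\ge u$ on $\partial\mathcal C$.

Suppose that $u-V$ has a positive maximum over $\overline{\mathcal C}$, which must be attained at a point $x\in\mathcal C$. Then $A:=O^TD^2V\,O$, evaluated at $x$, belongs to $\Gamma$, and $\sigma_k(A)\ge\inf f$. We have $|A|\le cR^{-2}$. The term $Dz\otimes Dz$ does not contribute to $A'$, so $|A'|\le c$. For $R$ small we also have
\[
Y\cdot(O^TD^2z\,O)'\le-\kappa_0/2,\qquad|\mathfrak m(x)|\le c|x_n|+o_R|s|\le cz+o_R|s| .
\]
Here $o_R\to0$ as $R\to0$, at a rate determined by the moduli of continuity of $D^3\varphi$ and $D^3\gamma$. Using $z\ge\varsigma|s|^2$ and Young's inequality, for $R$ small we find
\[
Y\cdot A'\le cz+o_R|s|-\kappa_0MR^{-2}z+c\delta R^2\le c\,(o_R^2+\delta)R^2 .
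\]
By \eqref{alg2} and \eqref{YB},
\[
\inf f\le\sigma_k(A)\le cR^{-2}\sigma_{k-1}(A')\le c\,(o_R^2+\delta).
\]
This is false once $R$ and $\delta$ are fixed small enough. Hence $u\le V$ in $\mathcal C$. For $s=0$ this reads $w(te_n)\le(\lambda_*-\delta R^2)t+MR^{-2}t^2$, and the lemma follows.
\end{proof}

\subsection{The normal direction}

\begin{proposition}\label{normal}
In every boundary chart,
\[
|w(y)-g(0)y_n|\le cK^2|y|^2\qquad\text{for all $y\in\Ob$ with }|y|\le2\varrho .
\]
\end{proposition}

\begin{proof}
For $|s|\le r$ and $0\le t\le4\varrho$, let $v(s,t):=w(s,\gamma(s)+t)$ and $G(t):=v(0,t)$. In this region $|Dw|\le cK$, by \eqref{first} and \eqref{rel}. Moreover, both $\psi$ and $|\xi_e-(e+\partial_e\gamma\,e_n)|$ are bounded by $c(t+|s|^2)$. Proposition \ref{mixed} therefore gives
\[
|D_sv|\le cK(t+|s|^2).
\]
Fix $\vartheta\equiv\vartheta(\data)\in(0,1)$ such that $\delta_0\kappa-6\vartheta I'\in\Gamma'$. We integrate in $s$ and use Young's inequality. Since $Kr=\eps$ is small, we obtain
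\begin{equation}\label{vG}
|v(s,t)-G(t)|\le cK(t|s|+|s|^3)\le\vartheta|s|^2+cK^2t^2 .
\end{equation}

We claim that
\begin{equation}\label{Gsec}
G(2t_0)-2G(t_0)\le cK^2t_0^2\qquad\text{for }0<t_0\le2\varrho .
\end{equation}
Let $\lambda_0:=G(2t_0)/(2t_0)$. By \eqref{first} and Lemma \ref{barrier}, we have $-c\le\lambda_0\le\lambda_*-\delta_0$. For $M>0$ consider the matrix
\[
X:=D^2\varphi(0)-\lambda_0\kappa-4\vartheta I'+2M\,e_n\otimes e_n-\vartheta I .
\]
Its block $X'=B_*+(\lambda_*-\lambda_0)\kappa-5\vartheta I'$ is bounded and belongs to $\vartheta I'+\Gamma'$. By (C) we can fix $M\equiv M(\data)$ such that
\begin{equation}\label{Xbig}
X\in\Gamma,\qquad\sigma_k(X)>\sup f .
\end{equation}
On the cylinder $\{|s|\le r,\ 0\le t\le2t_0\}$ we minimize
\[
Z(s,t):=v(s,t)+2\vartheta|s|^2-Mt(t-2t_0)-\lambda_0t .
\]
Note that $Z(0,0)=Z(0,2t_0)=0$.

The minimum is not attained where $|s|=r$. Indeed, by \eqref{vG} and \eqref{rel}, there we have
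\[
Z(s,t)-Z(0,t)\ge\vartheta r^2-c\eps r^2>0 .
\]
Nor is it attained at an interior point. At such a point $|\partial_tv-\lambda_0|\le2Mt_0$, and the Hessian of $v$ is at least $-4\vartheta I'+2Me_n\otimes e_n$. Returning to the variable $x$, we would get
\[
D^2u\ge D^2\varphi-\partial_tv\,D^2\gamma-4\vartheta I'+2M\,(-D\gamma,1)\otimes(-D\gamma,1)\ge X+(\vartheta-cr)I\ge X,
\]
which contradicts \eqref{Xbig}.

Thus the minimum is attained where $t=0$ or $t=2t_0$. There \eqref{vG} gives $Z\ge-cK^2t_0^2$. In particular,
\[
-cK^2t_0^2\le Z(0,t_0)=G(t_0)-\tfrac12G(2t_0)+Mt_0^2,
\]
which proves \eqref{Gsec} because $K\ge1$.

Inequality \eqref{Gsec} says that $G(2t)/(2t)-G(t)/t\le cK^2t$. Summing over dyadic scales, we get $G(t)-g(0)t\le cK^2t^2$ for $t\le4\varrho$. On the other hand, $\Delta u>0$, so Proposition \ref{tang} and \eqref{rel} give $G''(t)\ge-c(1+\Lambda t)\ge-cK$. Therefore
\[
|G(t)-g(0)t|\le cK^2t^2\qquad\text{for }0\le t\le4\varrho .
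\]
Finally, a point $y\in\Ob$ with $|y|\le2\varrho$ has coordinates $|s|\le|y|\le r$ and $0\le t\le2|y|$, and $|t-y_n|\le c|y|^2$. The last display and \eqref{vG} conclude the proof.
\end{proof}

\section{Proofs of Theorems \ref{t1} and \ref{t2}}\label{sec6}

\subsection{Theorem \ref{t2}}
Assume that $\Lambda\ge\Lambda_0$. We apply Proposition \ref{iter} to all directions, with $\zeta\equiv1$ and $R=R_*$. To check \eqref{hyp} we use \eqref{Sbd} in three cases.
\begin{itemize}
\item If $h=R_*$, then $|w|\le c$ gives $S_{h,e}u(x)\le c$.
\item If $J$ meets $\partial\Omega$ and $h\ge\varrho$, then $|w|\le ch$ on $J$ by \eqref{first}. Hence $S_{h,e}u(x)\le c+c/\varrho=c+c\sqrt\eps\,\Lambda$.
\item If $J$ meets $\partial\Omega$ and $h<\varrho$, we take a boundary chart at a point of $J\cap\partial\Omega$. By Proposition \ref{normal}, on $J$ the function $w$ differs from a linear function by at most $cK^2h^2$. Hence $S_{h,e}u(x)\le cK^2=c\eps^2\Lambda$.
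\end{itemize}
So \eqref{hyp} holds with $m=c(1+\sqrt\eps\,\Lambda)$, and we arrive at
\[
\Lambda\le c+c\sqrt{\PP(\Lambda^{-1/2})}\,\Lambda,\qquad c\equiv c(\data).
\]
We enlarge $\Lambda_0$ one last time, so that $c\sqrt{\PP(\Lambda_0^{-1/2})}\le1/2$. Reabsorbing the last term gives $\Lambda\le2c$. In any case, then, $\Lambda\le\max\{\Lambda_0,2c\}$. The bounds on $u$ and $Du$ follow from \eqref{first}. \qed

\subsection{Theorem \ref{t1}}
In this subsection the constants depend on the quantities listed in Theorem \ref{t1}.

\medskip
\emph{Step 1: The a priori estimate.} Let $u\in C^{2,\alpha}(\Ob)$ be an admissible solution. Condition \eqref{assf} holds with $\omega(\tau)=(1+[\log f]_{0,\alpha})\tau^\alpha$, so Theorem \ref{t2} gives $|D^2u|\le c$. Hence $D^2u$ takes its values in the set
\[
\mathcal K:=\{A\in\Gamma\,:\ |A|\le c,\ \sigma_k(A)\ge\inf f\},
\]
which is a compact and convex subset of $\Gamma$. The operator
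\[
F(X):=\min_{A\in\mathcal K}\big[\log\sigma_k(A)+a(A)\cdot(X-A)\big],\qquad X\in\Sym^n,
\]
is concave and uniformly elliptic, and it equals $\log\sigma_k$ on $\mathcal K$. Thus $F(D^2u)=\log f$.

We now use the global estimate for concave, uniformly elliptic equations, due to Safonov \cite{Saf}; see also \cite{SS}. It provides $\beta_0\in(0,1)$, depending only on $n$ and on the ellipticity constants, such that for $0<\beta\le\beta_0$
\[
\|u\|_{C^{2,\beta}(\Ob)}\le c\big(\|u\|_{L^\infty(\Omega)}+\|\varphi\|_{C^{2,\beta}(\Ob)}+\|F(D^2u)\|_{C^{0,\beta}(\Ob)}+|F(0)|\big).
\]
With $\beta:=\min\{\alpha,\beta_0\}$ we get $\|u\|_{C^{2,\beta}(\Ob)}\le c$.

To reach the exponent $\alpha$, fix $x_0\in\Ob$ and set $A_0:=D^2u(x_0)$. Write the equation as
\[
a(A_0)\cdot D^2u=\log f-\mathcal H(D^2u),\qquad\mathcal H(A):=\log\sigma_k(A)-a(A_0)\cdot A .
\]
On $\mathcal K$ we have $|D\mathcal H(A)|\le c|A-A_0|$. Therefore
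\[
[\mathcal H(D^2u)]_{0,\alpha;\Omega\cap B_R(x_0)}\le cR^\beta[D^2u]_{0,\alpha;\Omega}.
\]
For small $R$, the interior and boundary Schauder estimates for linear equations \cite[Chapter 6]{GT} give
\[
[D^2u]_{0,\alpha;\Omega\cap B_{R/2}(x_0)}\le cR^\beta[D^2u]_{0,\alpha;\Omega}+c(R),
\]
where the first constant is independent of $R$. Pairs of points at distance at least $R/2$ are controlled by the bound on $|D^2u|$. We take the supremum over $x_0$ and fix $R$ with $cR^\beta\le1/2$. This yields $\|u\|_{C^{2,\alpha}(\Ob)}\le c$.

\medskip
\emph{Step 2: Existence and uniqueness.} For $N$ large, $u_0:=\varphi-Nb\in C^3(\Ob)$ is admissible, and $f_0:=\sigma_k(D^2u_0)$ is positive and Lipschitz. Consider the set of $\tau\in[0,1]$ for which \eqref{dir}, with datum $(1-\tau)f_0+\tau f$, has an admissible solution in $C^{2,\alpha}(\Ob)$. This set contains $0$. It is open, by the implicit function theorem and linear Schauder theory. It is closed by Step 1, since a limit in $C^2(\Ob)$ has its Hessian in $\overline\Gamma$ with $\sigma_k>0$, and hence in $\Gamma$. So the set contains $1$, and a solution $u$ exists.

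For small $\delta>0$, the functions $u-\delta b$ and $u+\delta b$ are admissible, and they are a strict subsolution and a strict supersolution, respectively. By comparison, any other admissible solution lies between them. Letting $\delta\to0$ gives uniqueness. \qed

\medskip
The last comparison applies equally to continuous viscosity solutions of \eqref{dir}. They therefore coincide with $u$ and belong to $C^{2,\alpha}(\Ob)$.

\begin{thebibliography}{99}\small

\bibitem{Ca} L. A. Caffarelli, Interior $W^{2,p}$ estimates for solutions of the Monge--Amp\`ere equation, \emph{Ann. of Math.} \textbf{131} (1990), 135--150.

\bibitem{CNS} L. Caffarelli, L. Nirenberg \& J. Spruck, The Dirichlet problem for nonlinear second order elliptic equations, III: Functions of the eigenvalues of the Hessian, \emph{Acta Math.} \textbf{155} (1985), 261--301.

\bibitem{CS} L. Caffarelli \& L. Silvestre, On the Evans--Krylov theorem, \emph{Proc. Amer. Math. Soc.} \textbf{138} (2010), 263--265.

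\bibitem{DM} C. De Filippis \& G. Mingione, Lipschitz bounds and nonautonomous integrals, \emph{Arch. Ration. Mech. Anal.} \textbf{242} (2021), 973--1057.

\bibitem{DHH} J. Deng, J. Hu, L. Huang, J. Liu, L. Sheng \& X. Zhang, An optimal interior $C^{2,\beta}$ estimate for the complex Monge--Amp\`ere equation, arXiv:2611.41865.

\bibitem{Ga} L. G\aa rding, An inequality for hyperbolic polynomials, \emph{J. Math. Mech.} \textbf{8} (1959), 957--965.

\bibitem{GT} D. Gilbarg \& N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem{Herm} \emph{Global $C^{2,\alpha}$ estimates for complex $k$-Hessian equations on compact Hermitian manifolds}, preprint, arXiv:2612.15060.

\bibitem{Gu} O. G\"uler, Hyperbolic polynomials and interior point methods for convex programming, \emph{Math. Oper. Res.} \textbf{22} (1997), 350--377.

\bibitem{HZ} L. Huang \& X. Zhang, The Dirichlet problem for complex Monge--Amp\`ere equations with H\"older continuous right-hand sides, arXiv:2611.11173.

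\bibitem{ITW} N. Ivochkina, N. S. Trudinger \& X.-J. Wang, The Dirichlet problem for degenerate Hessian equations, \emph{Comm. PDE} \textbf{29} (2004), 219--235.

\bibitem{JLZ} X. Jin, J. Liu \& X. Zhang, Interior regularity of real and complex $k$-Hessian equations, arXiv:2612.06142.

\bibitem{LWZ} H. Li, B. Wang \& K. Zheng, Global $C^{2,\alpha}$ estimate for complex Monge--Amp\`ere equations on compact K\"ahler manifolds, arXiv:2610.14870.

\bibitem{Ly} Y. Lyu, Interior $W^{2,p}$ regularity for the $k$-Hessian equation, arXiv:2611.25242.

\bibitem{Saf} M. V. Safonov, Classical solution of second-order nonlinear elliptic equations, \emph{Math. USSR-Izv.} \textbf{33} (1989), 597--612.

\bibitem{Sa} O. Savin, Pointwise $C^{2,\alpha}$ estimates at the boundary for the Monge--Amp\`ere equation, \emph{J. Amer. Math. Soc.} \textbf{26} (2013), 63--99.

\bibitem{SS} L. Silvestre \& B. Sirakov, Boundary regularity for viscosity solutions of fully nonlinear elliptic equations, \emph{Comm. PDE} \textbf{39} (2014), 1694--1717.

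\bibitem{Tr} N. S. Trudinger, On the Dirichlet problem for Hessian equations, \emph{Acta Math.} \textbf{175} (1995), 151--164.

\bibitem{TW} N. S. Trudinger \& X.-J. Wang, Boundary regularity for the Monge--Amp\`ere and affine maximal surface equations, \emph{Ann. of Math.} \textbf{167} (2008), 993--1028.

\bibitem{Ur} J. Urbas, On the existence of nonclassical solutions for two classes of fully nonlinear elliptic equations, \emph{Indiana Univ. Math. J.} \textbf{39} (1990), 355--382.

\bibitem{W96} X.-J. Wang, Regularity for Monge--Amp\`ere equation near the boundary, \emph{Analysis} \textbf{16} (1996), 101--107.

\bibitem{Wsur} X.-J. Wang, The $k$-Hessian equation, in \emph{Geometric analysis and PDEs}, Lecture Notes in Math. 1977, Springer, 2009, 177--252.

\end{thebibliography}
\end{document}
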